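\documentclass[twoside,10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\al{\alpha}
\newcommand\de{\delta}
\newcommand\ga{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\sg{\sigma}
\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}
\newcommand\mc{\mathcal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cspan}{\overline{span}}

\begin{document}
\title[Non-linear embeddings into reflexive spaces]{Unit balls, twisted sums, and non-linear embeddings into reflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
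\begin{abstract}
We show that a Banach space of arbitrary density embeds coarsely into a reflexive space if and only if its unit ball embeds uniformly into a reflexive space, and that all its snowflakes then admit bi-Lipschitz embeddings into reflexive spaces.
This settles a question going back to N.~J.~Kalton, with no separability assumption.
We also prove that this embeddability is a three-space property.
As applications, the predual of every von Neumann algebra embeds coarsely and uniformly into a reflexive space, and so do some infinite-dimensional $\mc L_\infty$-spaces.
\end{abstract}

\maketitle

Reflexive spaces form a large, but not universal, class of targets for non-linear embeddings.
By a result of Nathanial Brown and Erik Guentner \cite{BG05} they coarsely contain all metric spaces of bounded geometry.
Nigel Kalton \cite{K07} extended this to all stable metric spaces, and he also showed that $c_0$ and the James space do not embed (Theorem~\ref{t:kalton} below).
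His obstruction, property~$\mc Q$, rules out at once a coarse embedding of a space and a uniform embedding of its unit ball.
The question whether these two kinds of embeddability are in fact equivalent goes back to the problems that close \cite{K07}, and we know of no published answer.

In this note we prove the equivalence for all Banach spaces, separable or not.
Our main result is Theorem~\ref{t:main}.
It says more: a mapping of the unit ball that distinguishes just two scales already yields a bi-Lipschitz embedding of every snowflake of the whole space.
The principal tool is Theorem~\ref{t:glue}, which glues weakly compact families of functions along a mapping into a reflexive space.
The gluing loses nothing in the constants, so it can be repeated over arbitrarily many scales.

The remaining results are applications of these two theorems.
Corollary~\ref{c:predual} treats preduals of von Neumann algebras.
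In Theorem~\ref{t:fibre} we show that coarse embeddability of metric spaces into reflexive spaces is preserved by fibering, and in Corollary~\ref{c:3sp} that for Banach spaces it is a three-space property.
Finally, Jesús Suárez de la Fuente \cite{Su26} has recently found the first infinite-dimensional $\mc L_\infty$-spaces with property~$\mc Q$.
In Theorem~\ref{t:Linfty} we obtain $\mc L_\infty$-spaces that actually embed into reflexive spaces.

We start with the notation.
All Banach spaces are real; complex spaces are regarded as real ones.
The closed ball with centre $x$ and radius $r$ in a metric space is denoted by $B(x,r)$, and $B_X$ is the closed unit ball of a Banach space $X$.
For a set $M$ we denote by $\beta M$ the compact space of ultrafilters on $M$, and we identify $\ell_\infty(M)$ with $C(\beta M)$ by $f(p)=\lim_{x\to p}f(x)$.
``Almost all'' always refers to an ultrafilter.

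\begin{definition}
A mapping $f\colon(M,\rho)\to(N,d)$ between metric spaces has \emph{bounded expansion} if for each $s>0$ there is $K>0$ such that $\rho(x,y)\le s$ implies $d(f(x),f(y))\le K$.
It is a \emph{coarse embedding} if in addition for each $K>0$ there is $r>0$ such that $d(f(x),f(y))\le K$ implies $\rho(x,y)\le r$.
A family of embeddings is \emph{equi-coarse} if these constants can be chosen the same for all its members.
A \emph{uniform embedding} is an injection that is uniformly continuous together with its inverse.
\end{definition}

\begin{theorem}[\cite{K07}]\label{t:kalton}
Every stable metric space admits a simultaneously coarse and uniform embedding into a reflexive space.
If $X$ is $c_0$ or the James space, then $X$ does not embed coarsely, and $B_X$ does not embed uniformly, into any reflexive space.
\end{theorem}

Florent Baudier and Gilles Lancien \cite{BL15} sharpened the moduli in the first statement; see \cite{BSZ} for more on stability and property~$\mc Q$.
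Christian Rosendal \cite{Ro17} proved that a Banach space which embeds uniformly into $Y$ embeds coarsely into $\ell_2(Y)$.
That result needs an embedding of the whole space, and for a fixed target the ball is not enough.
Indeed, $B_{\ell_4}$ is uniformly homeomorphic to $B_{\ell_2}$, while $\ell_4$ does not embed coarsely into a Hilbert space \cite{JR06}.
The opposite passage, from a coarse embedding of $X$ into $Y$ to a uniform embedding of $B_X$ into $Y$, is the subject of \cite[Problem~5.3]{Br17}.

For the target $c_0(\Ga)$ the ball does suffice.
This was shown by Petr Hájek, Michal Johanis, and Thomas Schlumprecht \cite[Theorems~13 and~14]{HJS}, who pass from a ball to its double by refining a point-finite uniform covering without decreasing its Lebesgue number.
We will use their doubling scheme in the proof of Theorem~\ref{t:main}.
However, the coverings must be replaced by something else: by a theorem of Jan Pelant and Vojtěch Rödl \cite{PR92}, already $\ell_2(\omega_\omega)$ has no point-finite uniform covering by sets of uniformly bounded diameter.
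Our replacement is a one-sided strengthening of weak compactness.

\begin{definition}
Let $f$ and $f_i$, $i\in I$, be functions from a set $M$ to $[0,1]$ and let $\mc U$ be an ultrafilter on $I$.
We say that $f_i$ \emph{converge to $f$ from above} along $\mc U$ if
\begin{enumerate}[(L1)]
\item for each $\theta>0$ we have $f_i\ge f-\theta$ on all of $M$ for almost all $i$, and
\item $\lim_{i\to\mc U}f_i(p)\le f(p)$ for each $p\in\beta M$.
\end{enumerate}
A set $\Phi$ of functions from $M$ to $[0,1]$ is \emph{lower compact} if every indexed family in $\Phi$ converges from above along every ultrafilter.
The limit need not belong to~$\Phi$.
\end{definition}

Conditions (L1) and (L2) together imply that $f_i\to f$ pointwise on $\beta M$.
By Grothendieck's theorem, a bounded and pointwise relatively compact subset of a $C(K)$-space is relatively weakly compact.
Thus \emph{every lower compact set is relatively weakly compact in $\ell_\infty(M)$}.
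The purpose of (L1) is to make part (d) below true.

\begin{fact}\label{f:lc}
\leavevmode
\begin{enumerate}[(a)]
\item Finite sets are lower compact, and so are subsets and finite unions of lower compact sets.
\item Convergence from above is preserved by finite maxima and minima and by the operation $f\mapsto\min\{2f,1\}$.
\item Let $A\subset M$, let $\pi\colon A\to N$ be any mapping, and let $\Phi$ be lower compact on $N$.
Then the functions $f\circ\pi$, $f\in\Phi$, extended by zero to $M$, form a lower compact set.
\item Let $(M,\rho)$ be a metric space and $L>0$, and put $\hat f(x)=\inf_{z\in M}\bigl(f(z)+L\rho(x,z)\bigr)$.
If $\Phi$ is lower compact, then so is $\hat\Phi=\{\hat f: f\in\Phi\}$.
\item Let $\Phi_n$, $n\in\N$, be lower compact, and let the functions in $\Phi_n$ vanish outside $A_n\subset M$.
If each point lies in at most three of the sets $A_n$, then $\bigcup_n\Phi_n$ is lower compact.
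\end{enumerate}
\end{fact}
\begin{proof}
(a)--(c) follow directly from the definition.

(d)
Let $f_i\to f$ from above.
Clearly (L1) passes to $\hat f_i$ and $\hat f$.
Given $\theta>0$, choose for each $x$ a point $\pi(x)$ with $f(\pi(x))+L\rho(x,\pi(x))\le\hat f(x)+\theta$.
Then $\hat f_i\le\hat f+\theta+(f_i-f)\circ\pi$.
The last term tends to $0$ pointwise on $\beta M$, which gives (L2).

(e)
Let $f_i\in\Phi_{n(i)}$.
If $n(i)$ is the same for almost all $i$, we use the assumption.
Otherwise each finite subset of $\N$ is avoided by $n(i)$ for almost all $i$.
Each $p\in\beta M$ contains at most three of the sets $A_n$, so $f_i(p)=0$ for almost all $i$.
Hence $f_i\to0$ from above.
\end{proof}

\begin{definition}
Let $M$ be a metric space and $\de,R>0$.
A function $f\colon M\to[0,1]$ is a \emph{$(\de,R)$-bump at $w$} if $f=1$ on $B(w,\de)$ and $f=0$ outside $B(w,R)$.
A set $A\subset M$ is \emph{$(\de,R)$-good} if some lower compact set of functions on $M$ contains a $(\de,R)$-bump at every point of $A$.
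\end{definition}

Subsets of good sets are good, and in a Banach space so are their translates.

\begin{fact}\label{f:good}
Let $(M,\rho)$ be a metric space and $A\subset M$.
\begin{enumerate}[(a)]
\item If $\diam A\le r$, then $A$ is $(\de,r+\de)$-good for each $\de>0$.
\item If all bounded subsets of $A$ are $(\de,R)$-good, then so is $A$.
\end{enumerate}
\end{fact}
\begin{proof}
(a)
The characteristic function of $\bigcup_{w\in A}B(w,\de)$ is a bump at all points of $A$.

(b)
Fix $o\in M$.
For $n\in\N$ take a lower compact set consisting of bumps at the points $w\in A$ with $(n-1)R\le\rho(w,o)<nR$.
These bumps vanish outside $\{x:(n-2)R\le\rho(x,o)<(n+1)R\}$, so Fact~\ref{f:lc}(e) applies.
\end{proof}

As in \cite{K07}, our reflexive spaces will come from the interpolation theorem of William Davis, Tadeusz Figiel, William Johnson, and Aleksander Pełczyński.

\begin{theorem}[\cite{DFJP}]\label{t:dfjp}
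Let $E$ be a Banach space and let $K\subset B_E$ be relatively weakly compact.
Then there are a reflexive space $Z$ and a one-to-one linear operator $J\colon Z\to E$ with $\norm J\le3$ and $K\subset J(B_Z)$.
\end{theorem}

(The bound holds for the original construction: if $W$ is the closed absolutely convex hull of $K$, then $J(B_Z)\subset2W+\frac12B_E$.)

\begin{lemma}\label{l:map}
Let a metric space $(M,\rho)$ be $(\de,R)$-good and let $0<b<1$.
Then there are a reflexive space $Z$ and $g\colon M\to Z$ such that for all $x,y\in M$
\[
\norm{g(x)-g(y)}\le\min\bigl\{1,(\rho(x,y)/\de)^b\bigr\},\qquad
\norm{g(x)-g(y)}\ge\tfrac13\quad\text{if $\rho(x,y)>R$.}
\]
\end{lemma}
\begin{proof}
Let $\Phi$ be a lower compact set containing a bump at each point, and apply Fact~\ref{f:lc}(d) with $L=1/\de$.
The functions in $\hat\Phi$ are $L$-Lipschitz.
If $f$ is a bump at $w$, then $\hat f(w)=1$ and $\hat f=0$ outside $B(w,R)$.
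Put $E=\ell_\infty(\hat\Phi)$ and define $h\colon M\to E$ by $h(x)=(f(x))_{f\in\hat\Phi}$.
Then $\norm{h(x)-h(y)}\le\min\{1,\rho(x,y)/\de\}$, and $\norm{h(x)-h(y)}=1$ if $\rho(x,y)>R$.

The natural operator $\ell_1(\hat\Phi)\to\ell_\infty(M)$ is weakly compact by Krein's theorem, and so its adjoint is weakly compact by Gantmacher's theorem.
The adjoint sends the evaluation at $x$ to $h(x)$.
Hence $h(M)$ is relatively weakly compact.
Set
\[
K=\left\{\frac{h(x)-h(y)}{\min\{1,(\rho(x,y)/\de)^b\}}: x\neq y\right\}\subset B_E.
\]
For each $0<t<1$ we have $K\subset t^{1-b}B_E\cup[0,t^{-b}]\cdot\bigl(h(M)-h(M)\bigr)$, according to whether $\rho(x,y)\le t\de$ or not.
Thus $K$ lies in arbitrarily small neighbourhoods of weakly compact sets, and so it is relatively weakly compact.
Take $Z$ and $J$ from Theorem~\ref{t:dfjp}, fix $o\in M$, and put $g(x)=J^{-1}\bigl(h(x)-h(o)\bigr)$.
\end{proof}

To produce good sets we need coordinates in reflexive spaces.
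A biorthogonal system $\{e_\ga;e^*_\ga\}_{\ga\in\Ga}$ in a Banach space $Y$ is a \emph{strong Markushevich basis} if for every $\Lambda\subset\Ga$
\[
Y_\Lambda:=\cspan\{e_\ga:\ga\in\Lambda\}=\{y\in Y: e^*_\ga(y)=0\text{ for all }\ga\in\Ga\setminus\Lambda\}.
\]
The separable case of the next theorem is due to Paolo Terenzi \cite{Te94}.
For the general case see \cite[Chapter~5]{HMVZ} or \cite[Theorem~1.2]{Ka20}.

\begin{theorem}\label{t:basis}
Every reflexive space has a strong Markushevich basis.
\end{theorem}

Let $Y$ be reflexive, fix such a basis, and let $\mc F$ be the set of all finite subsets of $\Ga$.
We will use the basis through the following observation:
\begin{itemize}
\item[($*$)]
Let $T_j\in\mc F$, let $u_j\in Y_{T_j}$ be bounded, and let $u$ be their weak limit along an ultrafilter.
Then for each $\theta>0$ there are $S\in\mc F$ and $u'\in Y_S$ such that $\norm{u-u'}<\theta$ and $S\subset T_j$ for almost all $j$.
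\end{itemize}
Indeed, let $\Lambda$ be the set of those $\ga$ that belong to $T_j$ for almost all $j$.
Then $e^*_\ga(u)=0$ for $\ga\notin\Lambda$.
So $u\in Y_\Lambda$, and $u$ can be approximated by a vector supported on a finite subset of $\Lambda$.

\begin{lemma}\label{l:finite}
Let $\tau\colon Y\to[0,\infty)$ be convex and $1$-Lipschitz, with $\tau(u)\to\infty$ as $\norm u\to\infty$.
For $S\in\mc F$ put $\tau[S]=\inf_{u\in Y_S}\tau(u)$.
Then for each $\theta>0$ there is $P\in\mc F$ such that $\tau[S\cap P]\le\tau[S]+\theta$ for all $S\in\mc F$.
\end{lemma}
\begin{proof}
Otherwise for each $P\in\mc F$ there are $S_P\in\mc F$ and $u_P\in Y_{S_P}$ with $\tau(u_P)+\theta<\tau[S_P\cap P]$.
The vectors $u_P$ are bounded, since $\tau(u_P)<\tau(0)$.
Let $\mc V$ be an ultrafilter on $\mc F$ containing the set $\{P: P\supset Q\}$ for each $Q\in\mc F$, and let $u$ be the weak limit of $u_P$ along $\mc V$.
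Take $S$ and $u'$ from ($*$) with $\norm{u-u'}<\theta/2$.
For almost all $P$ we have $S\subset S_P\cap P$, and so
\[
\tau(u_P)+\theta<\tau[S_P\cap P]\le\tau(u')\le\tau(u)+\tfrac\theta2.
\]
But $\tau$ is weakly lower semi-continuous, so $\tau(u)\le\lim_{P\to\mc V}\tau(u_P)$, a contradiction.
\end{proof}

We can now prove the gluing theorem.
Note that the same $\de$ and $R$ appear in its assumption and in its conclusion.

\begin{theorem}\label{t:glue}
Let $M$ be a metric space, $A\subset M$, and $\de,R>0$.
Let $Y$ be reflexive and let $F\colon M\to Y$ be bounded on bounded subsets of $A$.
Assume that
\begin{enumerate}[(1)]
\item $\norm{F(x)-F(w)}\le1$ whenever $w\in A$ and $x\in B(w,\de)$;
\item every $U\subset A$ with $\diam F(U)\le6$ is $(\de,R)$-good.
\end{enumerate}
Then $A$ is $(\de,R)$-good.
\end{theorem}

Each finite set of coordinates that locates $F(w)$ supplies a bump at $w$.
Instead of selecting one of these sets we combine all of them, using a max--min expression of the kind known as the Sugeno integral \cite{Sug}.

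\begin{proof}[Proof of Theorem~\ref{t:glue}]
By Fact~\ref{f:good}(b) we may assume that $A$ is bounded.
After redefining $F$ to be $0$ outside $\bigcup_{w\in A}B(w,\de)$ we may also assume that $\norm{F(x)}\le C$ for all $x\in M$.
All bumps in this proof are $(\de,R)$-bumps.

Let $S\in\mc F$.
The compact set $\{u\in Y_S:\norm u\le C+2\}$ is covered by finitely many balls of radius $1$.
Hence $\{w\in A:\dist(F(w),Y_S)<2\}$ is a finite union of sets $U$ with $\diam F(U)\le6$.
By (2) and Fact~\ref{f:lc}(a) there is a lower compact set $\Psi_S$ that contains the constant $1$ and a bump at each $w\in A$ with $\dist(F(w),Y_S)<2$.

For $w\in A$ and $S\in\mc F$ put
\[
\sg_w(S)=\max\bigl\{0,\,1-\tfrac12\dist(F(w),Y_S)\bigr\}.
\]
Let $\psi_{w,S}\in\Psi_S$ be a bump at $w$ if $\sg_w(S)>0$, and let $\psi_{w,S}=1$ otherwise.
For $T\in\mc F$ and $x\in M$ define
\begin{align}
\Theta_w(T,x)&=\max_{S\subset T}\,\min\Bigl\{\sg_w(S),\ \min_{S'\subset S}\psi_{w,S'}(x)\Bigr\},\label{e:Theta}\\
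\varphi_w(x)&=\inf_{T\in\mc F}\Bigl(\Theta_w(T,x)+\tfrac12\dist(F(x),Y_T)\Bigr).\label{e:phi}
\end{align}
Since $\inf_T\dist(F(x),Y_T)=0$, we have $0\le\varphi_w\le1$.

If $x\notin B(w,R)$, then for each $S$ either $\sg_w(S)=0$ or $\psi_{w,S}(x)=0$.
So $\Theta_w(\cdot,x)=0$ and $\varphi_w(x)=0$.
If $x\in B(w,\de)$, then $\psi_{w,S}(x)=1$ for all $S$.
So by (1)
\[
\Theta_w(T,x)=\sg_w(T)\ge1-\tfrac12\dist(F(w),Y_T)\ge\tfrac12-\tfrac12\dist(F(x),Y_T)
\]
for all $T$, and $\varphi_w(x)\ge\frac12$.
Thus $\min\{2\varphi_w,1\}$ is a bump at $w$.
By Fact~\ref{f:lc}(b) it remains to show that $\varphi_w$ converge from above along any given ultrafilter $\mc U$ on $A$.

We first identify the limit.
Put $\tau_w(u)=\norm{F(w)-u}$ and $\tau=\lim_{w\to\mc U}\tau_w$.
All these functions satisfy the assumptions of Lemma~\ref{l:finite}.
For $S\in\mc F$ their infima over $Y_S$ can be computed on the compact set $Y_S\cap2CB_Y$, where the convergence is uniform.
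Hence
\[
\sg(S):=\max\bigl\{0,\,1-\tfrac12\tau[S]\bigr\}=\lim_{w\to\mc U}\sg_w(S).
\]
As $\Psi_S$ is lower compact, the functions $\psi_{w,S}$ converge from above to some $\psi_S$.
Define $\Theta$ and $\varphi$ by \eqref{e:Theta} and \eqref{e:phi} with $\sg$ and $\psi_S$ in place of $\sg_w$ and $\psi_{w,S}$.
By Fact~\ref{f:lc}(b),
\begin{equation}\label{e:conv}
\Theta_w(T,\cdot)\to\Theta(T,\cdot)\quad\text{from above for each fixed $T\in\mc F$.}
\end{equation}
Both $\Theta$ and $\Theta_w$ are non-decreasing in $T$.
Fix $0<\theta<1$, and let $P$ and $P_w$ be the sets given by Lemma~\ref{l:finite} for $\tau$ and $\tau_w$.
Replacing $S$ by $S\cap P$ decreases $\sg(S)$ by at most $\theta$ and does not decrease $\min_{S'\subset S}\psi_{S'}$.
The same applies to $P_w$, $\sg_w$, and $\psi_{w,S'}$.
Therefore for all $T\in\mc F$ and $x\in M$
\begin{equation}\label{e:cut}
\Theta(T,x)\le\Theta(T\cap P,x)+\theta,\qquad\Theta_w(T,x)\le\Theta_w(T\cap P_w,x)+\theta.
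\end{equation}

To verify (L1), apply \eqref{e:conv} to the finitely many subsets of $P$.
For almost all $w$ we obtain, for all $T$ and $x$ simultaneously,
\[
\Theta_w(T,x)\ge\Theta_w(T\cap P,x)\ge\Theta(T\cap P,x)-\theta\ge\Theta(T,x)-2\theta.
\]
So $\varphi_w\ge\varphi-2\theta$ for almost all $w$.

To verify (L2), fix $p\in\beta M$.
For each $x\in M$ choose $T_x\in\mc F$ and $u_x\in Y_{T_x}$ with
\begin{equation}\label{e:opt}
\Theta(T_x,x)+\tfrac12\norm{F(x)-u_x}\le\varphi(x)+\theta.
\end{equation}
The vectors $u_x$ are bounded; let $u$ be their weak limit along $p$.
By ($*$) there are $S\in\mc F$ and $u'\in Y_S$ such that $\norm{u-u'}<\theta$ and $S\subset T_x$ for $p$-almost all $x$.
Note that $S$ does not depend on $w$.

Now fix $w\in A$ and put $\Pi y=\sum_{\ga\in P_w}e^*_\ga(y)e_\ga$.
Since $\Pi$ has finite rank, $\norm{\Pi(u_x-u)}<\theta$ for $p$-almost all $x$.
The vector $(I-\Pi)(u_x-u)$ belongs to $Y_{\Ga\setminus P_w}$, so it is within $\theta$ of some $v_x\in Y_{D_x}$, where $D_x\in\mc F$ is disjoint from $P_w$.
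Thus $\norm{u_x-u'-v_x}\le3\theta$ for $p$-almost all $x$.
We use $T=S\cup D_x$ in \eqref{e:phi}.
As $T\cap P_w\subset S$, it follows from \eqref{e:cut} and \eqref{e:opt} that for $p$-almost all $x$
\begin{align*}
\varphi_w(x)&\le\Theta_w(S,x)+\theta+\tfrac12\norm{F(x)-u_x}+\tfrac32\theta\\
&\le\varphi(x)+\Theta_w(S,x)-\Theta(T_x,x)+4\theta
\le\varphi(x)+\Theta_w(S,x)-\Theta(S,x)+4\theta.
\end{align*}
Hence $\varphi_w(p)\le\varphi(p)+\Theta_w(S,p)-\Theta(S,p)+4\theta$ for every $w\in A$.
By \eqref{e:conv} we get $\lim_{w\to\mc U}\varphi_w(p)\le\varphi(p)+4\theta$.
Since $\varphi$ does not depend on $\theta$, the proof is complete.
\end{proof}

\begin{theorem}\label{t:main}
For every Banach space $X$ the following statements are equivalent:
\begin{enumerate}[(i)]
\item $X$ embeds coarsely into a reflexive space.
\item $X$ embeds uniformly into a reflexive space.
\item $B_X$ embeds uniformly into a reflexive space.
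\item There are a reflexive space $Y$, a bounded mapping $F\colon B_X\to Y$, and $\de>0$ such that for all $x,y\in B_X$
\begin{align*}
\norm{x-y}\le\de&\ \Rightarrow\ \norm{F(x)-F(y)}\le1,\\
\norm{F(x)-F(y)}\le6&\ \Rightarrow\ \norm{x-y}\le\tfrac14.
\end{align*}
\item For each $0<\al<1$ there are a reflexive space $Z$, a mapping $g\colon X\to Z$, and $K>0$ such that
\[
\norm{x-y}^\al\le\norm{g(x)-g(y)}\le K\norm{x-y}^\al\quad\text{for all $x,y\in X$.}
\]
\end{enumerate}
\end{theorem}

The implication (ii)$\Rightarrow$(i) is contained in the result of \cite{Ro17} quoted above.
The exponent $\al=1$ cannot be allowed in (v): the stable space $\ell_1$ satisfies (i), but it has no bi-Lipschitz embedding into a reflexive space \cite{HM82}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
(v)$\Rightarrow$(i) and (v)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear.

(iii)$\Rightarrow$(iv)
A uniform embedding $f$ of $B_X$ is bounded, because $B_X$ is bounded and convex.
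Choose $a>0$ such that $\norm{f(x)-f(y)}\le6a$ implies $\norm{x-y}\le\frac14$.
Put $F=f/a$ and obtain $\de$ from the uniform continuity.

(i)$\Rightarrow$(iv)
Let $f$ be a coarse embedding.
Choose $a>0$ such that $\norm{x-y}\le1$ implies $\norm{f(x)-f(y)}\le a$.
Then choose $r>0$ such that $\norm{f(x)-f(y)}\le6a$ implies $\norm{x-y}\le r/4$.
Put $F(x)=f(rx)/a$ and $\de=1/r$.

(iv)$\Rightarrow$(v)
We may assume that $\de\le\frac12$.
Following the doubling scheme of \cite[Theorem~13]{HJS}, we show by induction that $A_n=2^nB_X$ is a $(\de,1)$-good subset of $X$ for each $n\ge-2$.
For $n=-2$ this follows from Fact~\ref{f:good}(a).
Let $n\ge-1$ and suppose that $A_{n-1}$ is $(\de,1)$-good.
Define $F_n(x)=F(2^{-n-1}x)$ for $x\in A_{n+1}$ and $F_n(x)=0$ elsewhere.
If $w\in A_n$ and $\norm{x-w}\le\de$, then $x\in A_{n+1}$ and $2^{-n-1}\norm{x-w}\le\de$, so $\norm{F_n(x)-F_n(w)}\le1$.
If $U\subset A_n$ and $\diam F_n(U)\le6$, then $\diam U\le2^{n-1}$.
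So $U$ lies in a translate of $A_{n-1}$ and is $(\de,1)$-good.
By Theorem~\ref{t:glue} the set $A_n$ is $(\de,1)$-good, which completes the induction.
By Fact~\ref{f:good}(b) the whole space $X$ is $(\de,1)$-good.

Fix $\al<b<1$ and let $g_0\colon X\to Z_0$ be given by Lemma~\ref{l:map}.
We may assume that $g_0(0)=0$.
Summing over all scales in the manner of Patrice Assouad \cite{As83}, we put
\[
g(x)=\bigl(6\cdot2^{k\al}g_0(2^{-k}x)\bigr)_{k\in\Z}.
\]
Let $t=\norm{x-y}>0$.
Splitting the sum at $2^k=t/\de$ into two geometric series we get
\[
\norm{g(x)-g(y)}_2^2\le36\sum_{k\in\Z}2^{2k\al}\min\bigl\{1,(2^{-k}t/\de)^{2b}\bigr\}\le K^2t^{2\al},
\]
where $K$ depends only on $\al$, $b$, and $\de$.
In particular, $g$ maps $X$ into the reflexive space $Z=\ell_2(\Z;Z_0)$.
For the lower estimate take $k$ with $1<2^{-k}t\le2$.
The $k$th coordinate of $g(x)-g(y)$ has norm at least $2\cdot2^{k\al}\ge t^\al$.
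\end{proof}

For any von Neumann algebra $\mc M$, the non-commutative Mazur mapping is a uniform homeomorphism between the unit balls of the predual $L_1(\mc M)$ and of the Hilbert space $L_2(\mc M)$.
This was proved by Yves Raynaud \cite{Ra02}, and with Hölder estimates by Éric Ricard \cite{Ri15}.
So (iii) holds and we obtain:

\begin{corollary}\label{c:predual}
The predual of every von Neumann algebra, and in particular the dual of every $C^*$-algebra, satisfies the statements of Theorem~\ref{t:main}.
\end{corollary}

We turn to permanence properties.
They rest on a description of embeddability that is valid in all metric spaces.

\begin{lemma}\label{l:metric}
A metric space $(M,\rho)$ embeds coarsely into a reflexive space if and only if for each $\de>0$ there is $R>0$ such that $M$ is $(\de,R)$-good.
For an equi-coarse family of embeddings, $R$ can be chosen to depend only on $\de$.
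\end{lemma}
\begin{proof}
$\Rightarrow$
Multiply the embedding by a constant to get a mapping $F$ such that $\rho(x,y)\le\de$ implies $\norm{F(x)-F(y)}\le1$.
Choose $r$ such that $\norm{F(x)-F(y)}\le6$ implies $\rho(x,y)\le r$.
By Fact~\ref{f:good}(a) and Theorem~\ref{t:glue} the space $M$ is $(\de,r+\de)$-good.

$\Leftarrow$
Let $M$ be $(2^n,R_n)$-good for $n\in\N$, and let $g_n\colon M\to Z_n$ be given by Lemma~\ref{l:map} with $b=\frac12$.
We may assume that all $g_n$ vanish at a fixed point.
Then $g=(g_n)_{n\in\N}$ maps $M$ into the reflexive space $(\sum Z_n)_{\ell_2}$ and $\norm{g(x)-g(y)}^2\le\rho(x,y)$.
Moreover, $\norm{g(x)-g(y)}^2\ge n/9$ whenever $\rho(x,y)>\max\{R_1,\dotsc,R_n\}$.
\end{proof}

The analogue of the next theorem for Hilbert spaces is false even for extensions of finitely generated groups, as was shown by Goulnara Arzhantseva and Romain Tessera \cite{AT19}.

\begin{theorem}\label{t:fibre}
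Let $f\colon(M,\rho)\to(N,d)$ have bounded expansion.
Suppose that $N$ embeds coarsely into a reflexive space, and that for each $r>0$ the spaces $f^{-1}(B(z,r))$, $z\in N$, embed equi-coarsely into reflexive spaces.
Then $M$ embeds coarsely into a reflexive space.
\end{theorem}
\begin{proof}
Fix $\de>0$ and choose $s$ such that $\rho(x,y)\le\de$ implies $d(f(x),f(y))\le s$.
Let $h$ be a coarse embedding of $N$ into a reflexive space, scaled so that $d(z,z')\le s$ implies $\norm{h(z)-h(z')}\le1$.
Choose $r$ such that $\norm{h(z)-h(z')}\le6$ implies $d(z,z')\le r$.
By Lemma~\ref{l:metric} there is $R$ such that each of the metric spaces $M_z=f^{-1}(B(z,r+s))$, $z\in N$, is $(\de,R)$-good in itself.

The mapping $F=h\circ f$ is bounded on bounded sets and satisfies assumption (1) of Theorem~\ref{t:glue} with $A=M$.
Let $U\subset M$ be non-empty with $\diam F(U)\le6$, and pick $z\in f(U)$.
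Then $B(w,\de)\subset M_z$ for each $w\in U$.
So a bump at $w\in U$ in the space $M_z$, extended by zero, is a bump at $w$ in $M$.
By Fact~\ref{f:lc}(c) the set $U$ is $(\de,R)$-good in $M$.
Thus $M$ is $(\de,R)$-good by Theorem~\ref{t:glue}, and Lemma~\ref{l:metric} finishes the proof.
\end{proof}

\begin{corollary}\label{c:3sp}
Let $X_0$ be a closed subspace of a Banach space $X$.
If both $X_0$ and $X/X_0$ satisfy the statements of Theorem~\ref{t:main}, then so does $X$.
\end{corollary}
\begin{proof}
Let $q\colon X\to X/X_0$ be the quotient mapping and let $r>0$.
The sets $q^{-1}(B(z,r))$ are translates of $V=q^{-1}(B(0,r))$.
For $x\in V$ choose $\pi(x)\in X_0$ with $\norm{x-\pi(x)}\le r+1$.
Then $\pi$ is a coarse embedding of $V$ into $X_0$, and Theorem~\ref{t:fibre} applies to $q$.
\end{proof}

Our last application uses the fact that statement (iv) tolerates small additive errors.
Let $0<\eta<1$.
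An inclusion $V\subset W$ of Banach spaces is \emph{$\eta$-admissible} if, isometrically,
\[
W=(B\oplus_1V)/\{(t,-ut): t\in T\},
\]
where $T$ is a closed subspace of a Banach space $B$, the operator $u\colon T\to V$ has norm at most $\eta$, and $v\in V$ is identified with the class of $(0,v)$.
The construction of Jean Bourgain and Gilles Pisier gives the following (see also \cite{LA13} and \cite[Section~3]{Su26}).

\begin{theorem}[\cite{BP83}]\label{t:bp}
Let $X$ be a separable infinite-dimensional Banach space and let $0<\eta<1$.
There are a Banach space $E$ and subspaces $X=X_0\subset X_1\subset\dotsb$ of $E$ with dense union such that $\dim X_n/X<\infty$ and $X_{n-1}\subset X_n$ is $\eta$-admissible for each $n\in\N$, and such that $X\subset\mc L\subset E$ for some separable $\mc L_\infty$-space $\mc L$.
\end{theorem}

It is shown in \cite{Su26} that $\mc L$ has property~$\mc Q$ if $X$ is reflexive and $\eta$ is small.
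By \cite{K07}, property~$\mc Q$ is a necessary condition for the embeddings that we construct next.
As in \cite{Su26}, we work in $E/X$ with best approximations and with inequality \eqref{e:adm} below, which is taken from \cite{BP83,LA13}.
What we add is that the ball of $E/X$ is, up to a small additive error, a subset of an $\ell_1$-sum of finite-dimensional spaces.

\begin{theorem}\label{t:Linfty}
Let $X$ be a separable infinite-dimensional Banach space that satisfies the statements of Theorem~\ref{t:main}, for instance a reflexive one.
Then $X$ is isometric to a subspace of a separable $\mc L_\infty$-space that satisfies them as well.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{t:bp} with $\eta=10^{-8}$.
By Corollary~\ref{c:3sp} it suffices to verify (iv) for $Z=E/X$.
The finite-dimensional spaces $Z_n=X_n/X$ have dense union in $Z$, and $Z_0=\{0\}$.

If $z_1,z_2,z_3\in Z_n$ and $z_1+z_2+z_3\in Z_{n-1}$, then
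\begin{equation}\label{e:adm}
\norm{z_1+z_2+z_3}\le\sum_{k=1}^3\bigl(\norm{z_k}-(1-\eta)\dist(z_k,Z_{n-1})\bigr).
\end{equation}
To see this, note that $Z_n$ is a quotient of $B\oplus_1X_{n-1}$.
Given $\theta>0$, represent $z_k$ by $(b_k,v_k)$ with $\norm{b_k}+\norm{v_k}\le\norm{z_k}+\theta$.
Then $b=\sum b_k$ belongs to $T$, and $\sum z_k$ is represented by $(0,ub+\sum v_k)$.
The norm of this pair is at most $\sum(\eta\norm{b_k}+\norm{v_k})\le\sum(\norm{z_k}+\theta-(1-\eta)\norm{b_k})$.
It remains to observe that $\dist(z_k,Z_{n-1})\le\norm{b_k}$.

Call $z\in Z_n$ \emph{$n$-minimal} if $\norm z=\dist(z,Z_{n-1})$.
Every coset of $Z_{n-1}$ in $Z_n$ contains such a vector.
By downward induction, each element of $Z_N$ is a sum $\sum_{n=1}^Nx_n$ with $x_n$ being $n$-minimal.
If $a\in Z_{n-1}$ and $z$ is $n$-minimal, then \eqref{e:adm} applied to $a+z$, $-z$, $0$ gives $\norm{a+z}\ge\norm a+(1-2\eta)\norm z$.
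Consequently, for every finite sum in which $x_n$ is $n$-minimal,
\begin{equation}\label{e:l1}
\tfrac12\sum_n\norm{x_n}\le\Bigl\lVert\sum_nx_n\Bigr\rVert\le\sum_n\norm{x_n}.
\end{equation}
For each $x\in B_Z$ fix such a finite sum with $\sum x_n\in B_Z$ and $\norm{x-\sum x_n}\le\eta$.
Then $\sum\norm{x_n}\le2$.
Let $\bar x_n$ be the class of $x_n$ in $Z_n/Z_{n-1}$.

For $x,y\in B_Z$ put $D(x,y)=\sum_n\norm{\bar x_n-\bar y_n}$, and let $r_n$ be an $n$-minimal vector in the coset $x_n-y_n+Z_{n-1}$.
Then $D(x,y)=\sum\norm{r_n}$, and \eqref{e:adm} applied to $x_n$, $-y_n$, $-r_n$ gives
\[
\norm{x_n-y_n-r_n}\le\eta\bigl(\norm{x_n}+\norm{y_n}+\norm{r_n}\bigr)\le2\eta\bigl(\norm{x_n}+\norm{y_n}\bigr).
\]
Hence $\norm{x-y-\sum r_n}\le10\eta$.
Together with \eqref{e:l1} for the vectors $r_n$ this yields
\begin{equation}\label{e:approx}
\norm{x-y}\le D(x,y)+10\eta,\qquad D(x,y)\le2\norm{x-y}+20\eta.
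\end{equation}

Finally we apply the Mazur mapping $m(a)=a/\sqrt{\norm a}$, $m(0)=0$.
In any normed space
\[
\norm{m(a)-m(a')}^2\le9\norm{a-a'},\qquad
\norm{a-a'}\le\bigl(\norm{m(a)}+\norm{m(a')}\bigr)\norm{m(a)-m(a')}.
\]
Indeed, if $\norm a\ge\norm{a'}$ and $a\neq0$, then $\norm{m(a)-m(a')}\le2\norm{a-a'}/\sqrt{\norm a}$ and $\norm{a-a'}\le2\norm a$, which gives the first inequality.
The second one follows from $a=\norm{m(a)}m(a)$ and the triangle inequality.
Define $H(x)=(m(\bar x_n))_{n\in\N}$.
This maps $B_Z$ into the reflexive space $(\sum Z_n/Z_{n-1})_{\ell_2}$, and $\norm{H(x)}\le\sqrt2$.
Summing over $n$ and using the Cauchy--Schwarz inequality we get
\[
\tfrac13D(x,y)\le\norm{H(x)-H(y)}\le3\sqrt{D(x,y)}.
\]
Put $F=H/(15\sqrt\eta)$ and $\de=\eta$.
If $\norm{x-y}\le\de$, then $D(x,y)\le22\eta$ by \eqref{e:approx}, and so $\norm{F(x)-F(y)}\le1$.
If $\norm{F(x)-F(y)}\le6$, then $\norm{x-y}\le270\sqrt\eta+10\eta<\frac14$.
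Thus $Z$ satisfies (iv).
\end{proof}

We made no attempt to optimise $\eta$, but the argument needs it to be small.

\begin{problem}
For which $0<\eta<1$ does the space $E/X$ from Theorem~\ref{t:bp} always embed coarsely into a reflexive space?
\end{problem}

The proof of Theorem~\ref{t:glue} gives no quantitative control of the weak compactness, so it does not answer the following question:

\begin{problem}
Suppose that both $X_0$ and $X/X_0$ embed coarsely into super-reflexive spaces.
Does $X$ embed coarsely into a super-reflexive space?
\end{problem}

\end{document}
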